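\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{paraga}.}\ }
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}\newcommand{\cU}{\mathcal U}
\newcommand{\om}{\omega}\newcommand{\eps}{\varepsilon}
\newcommand{\mes}{\operatorname{mes}}

\begin{document}

\title[The critical Gevrey index for Lyapunov exponents]{Analytic smoothing and the critical Gevrey index for Lyapunov exponents of quasi-periodic cocycles}
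\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Gevrey classes in which the Lyapunov exponents of quasi-periodic cocycles with $d$ frequencies are continuous. For almost every frequency vector, and for every badly approximable one, continuity holds in the class of index $s$ if and only if $s\le 1+1/d$. For $d=1$ this settles the borderline case $s=2$, and for $d\geq2$ it locates the transition. Up to and including the critical index we prove large deviation estimates and non-perturbative Anderson localization, with no transversality or large coupling assumption. Above it we construct Schr\"odinger cocycles with positive exponent which are limits of cocycles with zero exponent. The proof of continuity rests on an analytic smoothing whose width is matched with the spacing of the orbits.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

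\section{Introduction and main results}

\paraga This paper determines how much Gevrey regularity a quasi-periodic cocycle needs for its Lyapunov exponents to be stable under perturbation. Let $\om\in\T^d=\R^d/\Z^d$ generate an ergodic translation and let $A:\T^d\to GL_m(\C)$ be continuous. Set
$$
A^{(N)}(x)=A(x+(N-1)\om)\cdots A(x),\qquad u_N=\frac1N\log\|A^{(N)}\|,\qquad L^{(N)}(A)=\int_{\T^d}u_N .
$$
The top Lyapunov exponent is $L(A)=\lim L^{(N)}(A)=\inf L^{(N)}(A)$. The exponents $L_1\ge\dots\ge L_m$ are defined by $L_1+\dots+L_p=L(\wedge^pA)$. The function $L$ is upper semicontinuous for the sup-norm, and the question is whether it can drop. The main example comes from the operator
$$
(H_x\xi)_n=\xi_{n+1}+\xi_{n-1}+v(x+n\om)\xi_n
$$
on $\ell^2(\Z)$, whose transfer matrices at the energy $E$ are the iterates of $S_{E-v}$, where
$$
S_v=\begin{pmatrix}v&-1\\1&0\end{pmatrix}.
$$

\paraga {\bf The classical results.} In the analytic class the exponent is continuous. For Diophantine frequencies this follows from the large deviation estimates of Bourgain and Goldstein \cite{BG} and the avalanche principle of Goldstein and Schlag \cite{GS}. See \cite{BJ,B05,AJS,DK} for general frequencies and matrices. Moreover, positivity of the exponent implies Anderson localization for almost every frequency \cite{BG,B}. In the $C^\infty$ class, on the contrary, Wang and You found points of discontinuity \cite{WY1}, and then cocycles with positive exponent which are limits of cocycles with zero exponent \cite{WY2}.

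The Gevrey classes, of index $s>1$, lie between these two situations. For {\it one} frequency and $s<2$, continuity was proved by Klein \cite{K1} for Schr\"odinger cocycles and by Cheng, Ge, You and Zhou \cite{CGYZ} for $SL_2(\R)$ cocycles, under Diophantine conditions which X.~Wang has recently weakened \cite{W}. For $s>2$ and frequencies of bounded type, Ge, Wang, You and Zhao constructed points of discontinuity \cite{GWYZ}. Xu and Zhang have obtained Gevrey potentials for which the exponent is discontinuous in the energy \cite{XZ}. These works leave the case $s=2$ open.

For {\it several} frequencies, Klein \cite{K2} proved positivity, continuity in the energy and localization for Gevrey potentials, assuming large coupling and a transversality condition. To our knowledge, the index at which continuity breaks down was not known for any $d\ge2$.

\paraga {\bf Purpose of the work.} We settle both questions. Our starting point is the method by which Barbieri, Marco and Massetti \cite{BMM} extend Nekhoroshev's theorem to H\"older Hamiltonians. They replace the data by an analytic function whose Fourier norm on a strip is bounded independently of the width, apply the analytic theory, and carry the smoothing error as one more remainder. The width is a free parameter, which they tie to the cutoff in the small divisors.

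For cocycles, truncation at an order depending on the number $N$ of iterates is due to Klein \cite{K1}. Here we match the width, as in \cite{BMM}, with the scale of the small divisors. When $s=1+1/d$ the width is of order $N^{-1/d}$, the spacing of an orbit of length $N$. The resulting estimates contain no negative power of $N$, so that they give no large deviation bound by themselves. But they depend only on {\it ratios} of scales. For this reason the convergence of $L^{(N)}$, with no rate, suffices to start an induction.

\paraga {\bf Main results.} For $k\in\Z^d$ let $|k|$ be the $\ell^1$-norm. For $s\ge1$ and $h>0$, let $\cG^s_h$ be the space of scalar or matrix functions on $\T^d$ such that
$$
\|f\|_{s,h}=\sum_{k\in\Z^d}\|\hat f_k\|\,e^{h|k|^{1/s}}<\infty .
$$
Set $\Omega(K)=\min_{0<|k|\le K}\|k\cdot\om\|_\T$, where $\|\cdot\|_\T$ is the distance to the integers.

\begin{defn}
We write $\om\in\cR$ if for every $a>0$ there are $\gamma>0$ and infinitely many positive integers $R$ such that
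\begin{equation}\label{R}
\Omega(K)\ge\gamma K^{-d}(R/K)^a\qquad\text{for all }K\ge R .
\end{equation}
\end{defn}

This condition is in the spirit of the recurrent Diophantine condition of \cite{AKr}. The set $\cR$ contains the badly approximable vectors, and it has full measure (Lemma \ref{full}).

\begin{thm}[The critical index]\label{main}
Let $d\ge1$, $\om\in\cR$ and $h>0$.
\begin{enumerate}
\item If $s\le1+1/d$, all the Lyapunov exponents are continuous on $\cG^s_h(\T^d,GL_m(\C))$, for every $m$.
\item If $s>1+1/d$, there are real functions $v_J\to v$ in $\cG^s_h$ such that $L(S_v)\ge1/2$ and $L(S_{v_J})=0$ for all $J$.
\end{enumerate}
\end{thm}

Thus positivity of the exponent is also an open condition exactly when $s\le1+1/d$. The first assertion has a quantitative form. For $M\ge1$, let $\cK$ be the set of cocycles with $\|A\|_{s,h}\le M$ and $\|A^{-1}\|_\infty\le M$, endowed with the {\it sup-norm} distance.

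\begin{thm}[Stability estimates]\label{quant}
Let $\om\in\cR$, $s\le1+1/d$, and let $A_*\in\cK$ satisfy $L_1(A_*)>L_2(A_*)$. There are a neighborhood $\cU$ of $A_*$ in $\cK$ and positive constants $C$, $N_*$ and $\sigma=\sigma(d)$ such that, for $A,B\in\cU$ and $N\ge N_*$,
\begin{gather}
\sup u_N\le L(A)+N^{-\sigma},\qquad \mes\{u_N<L(A)-N^{-\sigma}\}\le e^{-N^\sigma},\label{LDT}\\
|L(A)-L(B)|\le C\exp\big(-\big|\log\|A-B\|_\infty\big|^\sigma\big).\label{modulus}
\end{gather}
\end{thm}

\begin{thm}[Localization]\label{AL}
Let $v\in\cG^s_h$ be real, with $s\le1+1/d$, and let $x_0\in\T^d$. For almost every $\om$, the operator $H_{x_0}$ has pure point spectrum with exponentially decaying eigenfunctions in the open set $\{E\in\R:L(S_{E-v})>0\}$.
\end{thm}

\begin{rmk}\
\begin{itemize}
\item For $d=1$, our contribution is the endpoint $s=2$. In that dimension, discontinuity for $s>2$ goes back to \cite{GWYZ}.
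\item The proof of (1) gives continuity for the sup-norm on every set $\cK$, and $h$ is arbitrary in (2). Hence the result does not depend on the choice of Gevrey norms.
\end{itemize}
\end{rmk}

\paraga {\bf Prospects.} We do not determine the critical index for the null set of frequencies outside $\cR$. It would also be interesting to locate the transition in the finer scale of Denjoy--Carleman classes.

Section 2 describes the method and Section 3 the function spaces. Section 4 contains the smoothing estimates. The positive results are proved in Section 5 and the counterexample is built in Section 6. The appendices collect arithmetic lemmas and classical tools.

\section{General setting and classical methods}

This section is informal and is not used in the proofs.

\paraga {\bf Large deviations and the avalanche principle.} For an analytic cocycle, $u_N$ is plurisubharmonic and bounded on a fixed strip, and it changes by $O(1/N)$ under translation by $\om$. These facts force $u_N$ to be close to its mean outside a small set. When $L_1>L_2$, the matrices $A^{(N)}(x)$ are then mostly close to rank one, and the norm of a long product can be computed from products of two neighbors. This gives a locally uniform rate for $L^{(N)}\to L$, hence continuity.

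\paraga {\bf The two competing scales.} A Gevrey cocycle is approximated within $e^{-CN}$ by one which is analytic and bounded on a strip of width $N^{1-s}$. Plurisubharmonicity therefore controls $u_N$ only on balls of that radius. Almost invariance carries information along orbits of length $N$, whose spacing is $N^{-1/d}$. The two can be combined when $N^{1-s}\gtrsim N^{-1/d}$.

\paraga {\bf The mechanism of instability.} As in \cite{Y,WY1,WY2,GWYZ}, the exponent is lowered by bringing the unstable direction close to the stable one. A cube of side $\delta$ has about $\delta^{-d}$ disjoint iterates. On this cube, the angle between the two directions can be brought down to $\exp(-\delta^{-d+\eps})$ with almost no effect on the exponent. A further perturbation, of the size of this angle, brings it to $\exp(-c\delta^{-d})$ and removes a fixed fraction of the exponent. That perturbation has frequencies up to about $\delta^{-d-1}$, so it is small in $\cG^s_h$ when $(d+1)/s<d$. We implement this by explicit conjugations, in the manner of Anosov and Katok \cite{AK}, so that no estimate on invariant directions is needed.

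\section{Functional setting}

\paraga {\bf Fourier norms.} Points of $\R^d$ are measured in the sup-norm, but balls are Euclidean. The letters $C,c$ denote positive constants. The space $\cG^s_h$ is a Banach algebra, and $\|f\|_{s',h}\le\|f\|_{s,h}$ for $s\le s'$. It is thus enough to prove the positive results for $s=1+1/d$.

In the rest of this section $s>1+1/d$. Fix $\beta\in(1/s,1)$ so close to $1$ that
$$
\nu:=\frac{1+d/\beta}{s}<d .
$$
The norms
$$
|f|_\delta=\sum_k\|\hat f_k\|\,e^{(\delta|k|)^\beta}
$$
are submultiplicative, translation invariant and increasing in $\delta$, and they dominate the sup-norm.

\begin{lemma}\label{compare}
Fix $C_0>0$. If $\delta$ is small, $\|f\|_\infty\le\theta$ and $|f|_\delta\le\theta\exp(C_0\delta^{-d})$, then $\|f\|_{s,2h}\le\theta\exp(C\delta^{-\nu})$.
\end{lemma}

\begin{proof}
Let $K=(2C_0)^{1/\beta}\delta^{-1-d/\beta}$, so that $K^{1/s}=C\delta^{-\nu}$. Since $\nu<d$ and $\beta>1/s$, we have $(\delta|k|)^\beta\ge C_0\delta^{-d}+2h|k|^{1/s}$ for $|k|\ge K$. These harmonics contribute at most $\theta$. The others contribute at most $\theta(2K+1)^de^{2hK^{1/s}}$.
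\end{proof}

\paraga {\bf Bump functions.} Fix $\psi:\R^d\to[0,1]$, equal to $1$ for $|x|\le1/2$, supported in $\{|x|<1\}$ and Gevrey of index smaller than $1/\beta$. Its Fourier transform is $O(e^{-3|\cdot|^\beta})$. For small $\delta$, let $\psi_\delta$ be the periodization of $\psi(x/\delta)$. Its Fourier coefficients are $\delta^d\hat\psi(\delta k)$ and its mean is $c_\psi\delta^d$, where $c_\psi=\int\psi$.

Let $\om\in\cR$, and let $\phi_\delta$ be the solution with zero mean of $\phi_\delta(\cdot+\om)-\phi_\delta=\psi_\delta-c_\psi\delta^d$. By \eqref{R} and \eqref{sums}, $\sum_{0<|k|\le K}\|k\cdot\om\|_\T^{-1}\le C_\eps K^{d+\eps}$ for every $\eps>0$. Summing over dyadic shells gives
\begin{equation}\label{bump}
|\psi_\delta|_\delta\le C,\qquad |\phi_\delta|_\delta\le C_\eps\delta^{-\eps}.
\end{equation}

\section{Analytic smoothing}

In Sections 4 and 5 we take $s=1+1/d$, and we set
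$$
b=\frac1{2d+5},\qquad a=\frac{b^2}{16}.
$$
Let $\om\in\cR$ and let $\gamma$ correspond to this value of $a$. We call $Q=R^d$ {\it admissible} if $R$ satisfies \eqref{R}. In this section $A\in\cK$, and the constants depend only on $d,m,h,M,\gamma$. {\it They do not depend on $Q$.}

\subsection{The smoothed cocycle}

\begin{prop}\label{smooth}
There are $c_0\in(0,1]$ and $\bar N$ with the following property. For $N\ge\bar N$ and $\rho_N=c_0N^{-1/d}$, there is a continuous periodic plurisubharmonic function $\tilde u_N$ on $\{|\operatorname{Im}z|\le\rho_N\}$ such that $|\tilde u_N|\le C$, and $|\tilde u_N-u_N|\le e^{-N}$ on $\T^d$. Moreover, for $0<\kappa\le1$ and $|y|\le\kappa\rho_N$,
\begin{equation}\label{convex}
\begin{split}
\sup_x\tilde u_N(x+iy)&\le\sup u_N+e^{-N}+C\kappa,\\
\int\tilde u_N(x+iy)\,dx&\le L^{(N)}+e^{-N}+C\kappa .
\end{split}
\end{equation}
\end{prop}

\begin{proof}
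Let $\tilde A$ be the truncation of the Fourier series of $A$ at the order $K=(C_1N/h)^s$, so that $\|\tilde A-A\|_\infty\le Me^{-C_1N}$. Since $K^{1-1/s}=(C_1N/h)^{1/d}$, we can choose $c_0$, depending on $C_1$, so that $2\pi\rho_N|k|\le\frac h2|k|^{1/s}$ for $|k|\le K$. The Fourier norm of $\tilde A$ on the strip is then at most $M$, and for $|y|\le\rho_N$
$$
\|\tilde A(x+iy)-\tilde A(x)\|\le2\pi\rho_N\sum_k|k|\,\|\hat A_k\|\,e^{h|k|^{1/s}/2}\le C\rho_N .
$$
So for large $N$ both $\tilde A$ and $\tilde A^{-1}$ are bounded by $2M$ on the strip. Set $\tilde u_N=\frac1N\log\|\tilde A^{(N)}\|$. On $\T^d$ we have $\|\tilde A^{(N)}-A^{(N)}\|\le N(2M)^Ne^{-C_1N}$ and $\|A^{(N)}\|\ge M^{-N}$. This gives $|\tilde u_N-u_N|\le e^{-N}$ if $C_1=C_1(M)$ is large. Finally, the left-hand sides in \eqref{convex} are convex functions of $y$, by plurisubharmonicity, and they are bounded by $C$ in absolute value. This gives \eqref{convex}.
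\end{proof}

\subsection{Two scale-invariant estimates}
Define the averages
$$
\cM_nf(x)=n^{-2}\sum_{i,j=0}^{n-1}f(x+(i+j)\om).
$$
Let $Q\ge\bar N$ be admissible, $N\ge Q$, $0<\kappa\le1$ and $r=\kappa\rho_N/10$. Then $r\le1/R$, $r^d=c\kappa^d/N$ and $rR=c\kappa(Q/N)^{1/d}$. By Lemma \ref{average}, if $|\hat f_k|\le B(1+r|k|)^{-2d-3}$ for all $k$, then
\begin{equation}\label{av}
\|\cM_nf-\hat f_0\|_\infty\le CB\,(N/n)^2\,\kappa^{-2d-2}\,(N/Q)^{2a}.
\end{equation}

\begin{lemma}[Upper bound]\label{upper}
For $N'\ge N\ge Q$,
$$
\sup u_{N'}\le L^{(N)}+e^{-N}\!\cdot2+C(N/Q)^{2a}(N/N')^b .
$$
\end{lemma}

\begin{proof}
Take $\kappa=(N/N')^b$ and $n=\lceil\sqrt{NN'}\,\rceil$. Let $\Phi$ be a smooth radial probability density supported in the unit ball of $\C^d$, and set
$$
f(x)=\int\tilde u_N(x+rz)\Phi(z)\,dz .
$$
The submean inequality gives $u_N\le f+e^{-N}$, and \eqref{convex} gives $\hat f_0\le L^{(N)}+e^{-N}+C\kappa$. Integrating first in $\operatorname{Re}z$ and using $|\tilde u_N|\le C$, we get $|\hat f_k|\le C(1+r|k|)^{-2d-3}$. Since $(N/n)^2\le\kappa^{2d+5}$, \eqref{av} yields
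$$
\cM_nu_N\le L^{(N)}+2e^{-N}+C(N/Q)^{2a}\kappa .
$$
Now cut $A^{(N')}$ into blocks of length $N$ and average over the $N$ positions of the first cut. This gives
$$
N'u_{N'}(x)\le\sum_{j=0}^{N'-1}u_N(x+j\om)+CN\le\sum_{j=0}^{N'-1}\cM_nu_N(x+j\om)+C(N+n).
$$
As $(N+n)/N'\le C\kappa$, the lemma follows.
\end{proof}

\begin{lemma}[Lower bound]\label{lower}
Let $N\ge Q$ and $1/N\le\eps\le1$. If $\sup u_N\le L^{(N)}+\eps$, then for every $\eta>0$
$$
\mes\{u_N<L^{(N)}-\eta\}\le C\exp\big(-c\,\eta\,(Q/N)^{2a}\eps^{-b}\big).
$$
\end{lemma}

\begin{proof}
Take $\kappa=\eps^b$ and $n=\lceil\kappa N\rceil\le2\kappa N$. The function $w=L^{(N)}+\eps-u_N$ is nonnegative with mean $\eps$, so $|\hat w_k|\le\eps$. Also $|w(\cdot+\om)-w|\le C/N$. Let $f$ be the convolution of $w$ with a fixed smooth probability density on the unit ball of $\R^d$, rescaled to radius $r$. By \eqref{av} with $B=C\eps$,
$$
f\le\cM_nf+Cn/N\le\eps+C\eps\kappa^{-2d-4}(N/Q)^{2a}+C\kappa\le C(N/Q)^{2a}\kappa .
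$$
Hence {\it every} real ball of radius $r$ contains a point where $w\le C(N/Q)^{2a}\kappa$.

By \eqref{convex}, for a suitable constant $C'\ge1$ the function $U=\tilde u_N-L^{(N)}-C'\kappa$ is nonpositive for $|\operatorname{Im}z|\le10r$. At the points just found, $U\ge-C(N/Q)^{2a}\kappa$. Moreover $u_N<L^{(N)}-\eta$ implies $U<-\eta$. It remains to apply Cartan's estimate (T2) on each real ball of radius $r$ and to average over its center.
\end{proof}

\section{Estimates of stability}

\subsection{Proof of Theorem \ref{quant}}
Write $L_*=L(A_*)$, $g=L_1(A_*)-L_2(A_*)$ and $\eta=g/100$. By (T1), for all $A$ close to $A_*$, all $x$ and all large $N$,
\begin{equation}\label{furman}
\|A^{(N)}(x)\|\le e^{N(L_*+\eta)},\qquad\|\wedge^2A^{(N)}(x)\|\le e^{N(2L_*-g+\eta)}.
\end{equation}
For a large admissible $Q$, set
$$
N_j=2^jQ,\qquad\ell_j=L^{(N_j)}(A),\qquad\Delta_j=\ell_j-\ell_{j+1}\ge0 .
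$$
We prove that, for a suitable $Q$ and all $A$ close to $A_*$,
\begin{equation}\label{ind}
|\ell_0-L_*|\le\frac\eta2,\qquad\Delta_j\le\frac{\eta}{10}\,2^{-j/2}\quad(j\ge0).
\end{equation}
The constants may now depend on $g$, but still not on $Q$.

\medskip
$\bullet$ {\bf The inductive step.} We claim that there is $J$, independent of $Q$, such that if \eqref{ind} holds up to an index $j\ge J$, then it holds for $j+1$.

Let $i\in\{j,j+1\}$. The hypothesis gives $\ell_i\ge L_*-\eta$ and $\ell_{\lfloor j/2\rfloor}-\ell_i\le C2^{-j/4}$. Lemma \ref{upper} with $N=N_{\lfloor j/2\rfloor}$ and $N'=N_i$ gives
$$
\sup u_{N_i}\le\ell_i+C2^{-j/4}+C2^{aj-bj/2}\le\ell_i+C2^{-bj/4}.
$$
For $J$ large we can apply Lemma \ref{lower} with $\eps=C2^{-bj/4}$. Since $b^2/4=4a$,
\begin{equation}\label{small}
\mes\{u_{N_i}<L_*-2\eta\}\le C\exp(-c\,2^{2aj}).
\end{equation}

We next use the avalanche principle \cite{GS,DK}, which is elementary for four matrices. Put $N=N_j$ and $G_p=A^{(N)}(x+pN\om)$ for $0\le p\le3$. By \eqref{small}, outside a set of measure $C\exp(-c2^{2aj})$ the four matrices and their three consecutive products satisfy
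$$
\|G_p\|\ge e^{N(L_*-2\eta)},\qquad\|G_{p+1}G_p\|\ge e^{2N(L_*-2\eta)}.
$$
At such points, \eqref{furman} shows that $G_p/\|G_p\|$ is within $e^{-95\eta N}$ of a matrix $\pi_p$ of rank one and norm one, and that
$$
\alpha_p:=\frac{\|G_{p+1}G_p\|}{\|G_{p+1}\|\,\|G_p\|}\ge e^{-6\eta N}.
$$
We have $\|\pi_3\pi_2\pi_1\pi_0\|=\|\pi_3\pi_2\|\,\|\pi_2\pi_1\|\,\|\pi_1\pi_0\|$. Therefore
$$
\frac{\|G_3G_2G_1G_0\|}{\prod_p\|G_p\|}=\alpha_0\alpha_1\alpha_2+O(e^{-95\eta N})=\alpha_0\alpha_1\alpha_2\big(1+O(e^{-77\eta N})\big).
$$
Take logarithms, divide by $N$ and integrate, using $|u_n|\le\log M$ on the exceptional set. Since $N\ge2^j$, we obtain
\begin{equation}\label{AP}
|\Delta_j-2\Delta_{j+1}|=|2\ell_{j+2}-3\ell_{j+1}+\ell_j|\le C\exp(-c\,2^{2aj}).
\end{equation}
As $1/2<2^{-1/2}$, this proves the claim if $J$ is large.

\medskip
$\bullet$ {\bf Choice of the initial scale.} With $J$ fixed, choose an admissible $Q$ so large that the preceding estimates apply and $|L^{(N)}(A_*)-L_*|<\eta2^{-J}/20$ for all $N\ge Q$. The finitely many functions $\ell_0,\dots,\ell_{J+1}$ are continuous in $A$. So \eqref{ind} holds up to the index $J$ on a neighborhood $\cU$ of $A_*$, and by induction it holds there for all $j$.

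\medskip
$\bullet$ {\bf Conclusion.} By \eqref{ind}, $0\le\ell_j-L(A)\le C2^{-j/2}$ on $\cU$. Let $N_j\le N<N_{j+1}$, with $j$ large. Lemma \ref{upper}, applied between $N_{\lfloor j/2\rfloor}$ and $N$, gives $\sup u_N\le L(A)+C2^{-bj/4}$. Since $L(A)\le L^{(N)}$, Lemma \ref{lower} gives
$$
\mes\{u_N<L(A)-N^{-\sigma}\}\le C\exp\big(-cN^{-\sigma}(N/Q)^{2a}\big).
$$
As $Q$ is now fixed, \eqref{LDT} follows with $\sigma=a/2$.

Summing \eqref{AP} gives $|L(A)-2\ell_{j+1}+\ell_j|\le\exp(-N_j^a)$ for large $j$. On $\cK$ the functions $\ell_j$ and $\ell_{j+1}$ are Lipschitz with constant $e^{CN_j}$. We obtain \eqref{modulus} by choosing $N_j$ comparable to a small multiple of $|\log\|A-B\|_\infty|$. \qed

\subsection{Proof of Theorem \ref{main}(1)}
We use the usual reduction to exterior powers \cite{AJS,DK}. Fix $A_*$ and let $\Sigma_p=L_1+\dots+L_p$. The functions $\Sigma_0=0$ and $\Sigma_m=\int\log|\det A|$ are continuous. If $L_p(A_*)>L_{p+1}(A_*)$, Theorem \ref{quant} applies to $\wedge^pA_*$, so $\Sigma_p$ is continuous at $A_*$. Between two consecutive indices of these kinds, $p\mapsto\Sigma_p(A_*)$ is affine, whereas $p\mapsto\Sigma_p(A)$ is concave for every $A$. Hence each $\Sigma_p$ is lower semicontinuous at $A_*$. It is also upper semicontinuous. \qed

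\subsection{Proof of Theorem \ref{AL}}
Given \eqref{LDT}, we follow the scheme of Bourgain and Goldstein \cite{BG}, \cite[Chapter 10]{B}. By Schnol's theorem, it suffices to show that every polynomially bounded solution of $H_{x_0}\xi=E\xi$ with $L(S_{E-v})>0$ decays exponentially. We only consider energies with $|E|\le\|v\|_\infty+3$.

\medskip
$\bullet$ {\bf Exclusion of frequencies.} Fix a rational $\vartheta>0$. For large $N$ let $P=N^{C_2}$ and $P'=P^{C_3}$, where $C_2$ and then $C_3$ are large integers depending on $d$. By truncating its Fourier series at the order $N^5$ and using Taylor's formula, we approximate $v$ within $e^{-N^2}$ by a real polynomial of degree $N^C$ on $[-N-1,N+1]^d$, and by one of degree $P^C$ on $[-P-1,P+1]^d$. The first defines an approximate $N$-step transfer matrix $\tilde S(x,\om,E)$. The second defines approximate restrictions $\tilde H_I(\om)$ of $H_{x_0}$ to the intervals $I\subset[-P,P]$. Set
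$$
\cB(\om,E)=\{x\in[0,1]^d:\|\tilde S(x,\om,E)\|_{HS}<e^{\vartheta N}\}.
$$
Call this set {\it thin} if it contains no cube of side $\tau=e^{-(\log N)^2}$. A thin set lies within $\tau$ of its boundary. By (T3) it has measure at most $N^C\tau$, and its complement in $[0,1]^d$ contains a cube of side $N^{-C}$.

Let $\mathcal S$ be the set of $(\om,x)\in[0,1]^{2d}$ such that, for some eigenvalue $E$ of some $\tilde H_I(\om)$, the set $\cB(\om,E)$ is thin and contains $x$. By (T3) and Fubini's theorem, $\mathcal S$ is semi-algebraic of degree at most $P^C$ and has measure at most $P^C\tau$. Apply (T4), with $\epsilon=200/P'$, to the planes $x=x_0+n\om-k$, where $k\in\Z^d$ and $P'\le|n|\le P'^2$. Only polynomially many of them, in terms of $N$, meet $[0,1]^{2d}$. If $C_3$ is large, it follows that outside a set of $\om$ of measure $N^{-2}$,
\begin{equation}\label{excl}
(\om,\,x_0+n\om\bmod\Z^d)\notin\mathcal S\qquad\text{for }P'\le|n|\le P'^2 .
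\end{equation}
By the Borel--Cantelli lemma, almost every $\om\in\cR$ satisfies \eqref{excl} for every $\vartheta$ and all large $N$. Fix such an $\om$.

\medskip
$\bullet$ {\bf Decay.} Let $\xi\ne0$ be a polynomially bounded solution, with $L=L(S_{E-v})>0$, and write $\Xi_n=(\xi_n,\xi_{n-1})$. Choose $\vartheta\in(0.97L,0.98L)$. For $E'$ near $E$, th set $\cB(\om,E')$ is thin for large $N$ by Theorem \ref{quant}, and $\|S_{E'-v}^{(n)}\|\le Ce^{1.01Ln}$ for all $n$ by (T1).

For $G,G'\in SL_2(\R)$ and any vector $X$,
$$
\|G'G\|\,\|GX\|\le\|G\|\,\|G'GX\|+\|G'\|\,\|X\| ,
$$
as one sees by decomposing $X$ along the singular directions of $G'G$. Suppose $|E'-E|\le e^{-LN/5}$ and $x_0+n\om\notin\cB(\om,E')$. Telescoping gives $\|S^{(N)}_{E-v}(x_0+n\om)\|\ge e^{\vartheta N}/2$, and therefore
\begin{equation}\label{poisson}
\|\Xi_{n+\lfloor N/2\rfloor}\|\le e^{-LN/3}\max(\|\Xi_n\|,\|\Xi_{n+N}\|).
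\end{equation}

First take $E'=E$. By Lemma \ref{average}, if $C_2$ is large, every orbit segment of length $P/4$ meets the complement of $\cB(\om,E)$. So \eqref{poisson} provides $n_\pm\in[1,P]$ with $\|\Xi_{\pm n_\pm}\|\le e^{-LN/4}$. Since $\Xi_0\neq0$, the restriction of $\xi$ to $I=[-n_-,n_+-1]$ is an approximate eigenvector, and $\tilde H_I(\om)$ has an eigenvalue $E'$ within $e^{-LN/5}$ of $E$.

With this $E'$, \eqref{excl} shows that \eqref{poisson} holds for all $P'\le|n|\le P'^2$. If $2P'\le|n|\le P'^2/2$, we may iterate it $\lfloor|n|/2N\rfloor$ times starting from $\Xi_n$. This gives $\|\Xi_n\|\le e^{-L|n|/7}$. As $N$ varies, these ranges cover all large $|n|$. \qed

\section{Instability above the critical index}

We prove Theorem \ref{main}(2). Let $s>1+1/d$, and take $\nu$ and $\psi$ as in Section 3. Write
$$
\Lambda(l)=\begin{pmatrix}e^l&0\\0&e^{-l}\end{pmatrix},\qquad
U^+(p)=\begin{pmatrix}1&p\\0&1\end{pmatrix},\qquad
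U^-(q)=\begin{pmatrix}1&0\\q&1\end{pmatrix}.
$$

\subsection{Setting of the parameters}
Choose $\zeta>0$ and then $\eps>0$ so small that
\begin{equation}\label{param}
(1+\zeta)^2\nu<d-3\eps,\qquad d+\eps<(1+\zeta)(d-3\eps).
\end{equation}
Take a sequence of scales with $\delta_0$ small and
$$
\delta_j^{(1+\zeta)^2}\le\delta_{j+1}\le\delta_j^{1+\zeta},
$$
containing infinitely many of the good scales of Lemma \ref{tower}. This is possible because every $\delta\le\delta_j^{1+\zeta}$ can be reached from $\delta_j$ in finitely many such steps. Let $I_j=\{|x|<\delta_j\}$ and $\psi_j=\psi_{\delta_j}$.

Step $j$ of the construction has a depth $D_j$ and a length $T_j$. Set
$$
\lambda_0=1,\qquad\lambda_{j+1}=\lambda_j-c_\psi D_j\delta_j^d .
$$
We allow two kinds of steps:
\begin{itemize}
\item a {\it mild} step, with $D_j=\delta_j^{-d+3\eps}$ and $T_j=\lfloor\delta_j^{-d+\eps}\rfloor$;
\item if $\delta_j$ is good, a {\it strong} step, with $D_j=c_*\lambda_j\delta_j^{-d}$ and $T_j=\lfloor c_1\delta_j^{-d}\rfloor$.
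\end{itemize}
In both cases the cubes $I_j+n\om$, $|n|\le T_j+1$, are disjoint by Lemma \ref{tower}.

Let $C_*$ be a large constant, to be fixed below. If $c_*$ and then $\delta_0$ are small, an induction gives $\lambda_j\ge2^{-j}\ge\delta_j^\eps$, and hence
\begin{equation}\label{DT}
\delta_j^{-d+3\eps}\le D_j\le\delta_j^{-d},\qquad\lambda_jT_j\ge C_*D_j .
\end{equation}
The constants $C$ below do not depend on $C_*$, $c_*$, $\delta_0$ or the choice of steps.

\subsection{The conjugations}
Set
$$
l_j=1-\sum_{i<j}D_i\psi_i,\qquad\theta_j=(e-e^{-1})\exp\Big(-\sum_{i<j}D_i\Big),\qquad\varphi_j=-\sum_{i<j}D_i\phi_{\delta_i}.
$$
The Birkhoff sums of $l_j$ are
\begin{equation}\label{birk}
l_j^{(n)}(x):=\sum_{i=0}^{n-1}l_j(x+i\om)=n\lambda_j+\varphi_j(x+n\om)-\varphi_j(x).
\end{equation}
Put $f_j=e^{D_j\psi_j}-1$ and $\chi_j=1-e^{-D_j\psi_j}$. Both are supported in $I_j$. Define
\begin{align*}
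p_j(x)&=\theta_j^{-1}\sum_{n=0}^{T_j}f_j(x+n\om)\,e^{-2l_j^{(n)}(x)},\\
q_j(x)&=\theta_j\sum_{n=1}^{T_j}f_j(x-n\om)\,e^{-2l_j^{(n)}(x-n\om)}.
\end{align*}
Let $p_j^*$ be the term $n=T_j+1$ that would come next in $p_j$, and let $q_j^*$ be the last term of $q_j$, prefactors included. Finally, set
$$
Z_0=\begin{pmatrix}1&1/\theta_0\\e^{-1}&e/\theta_0\end{pmatrix},\qquad W_j=U^+(p_j)U^-(q_j),\qquad Z_{j+1}=Z_jW_j,
$$
$$
A_j(x)=Z_j(x+\om)\,\Lambda(l_j(x))\,Z_j(x)^{-1}.
$$
All these matrices are in $SL_2(\R)$, and $A_0=S_{e+1/e}$. The map $Y_j=Z_j\Lambda(\varphi_j)$ conjugates $A_j$ to $\Lambda(\lambda_j)$, so $L(A_j)=\lambda_j$.

\begin{lemma}\label{algebra}
We have $A_{j+1}=A_j\big(U^-(\theta_j\chi_j)+F_j\big)$, where
$$
F_j=Z_j\begin{pmatrix}0&p_j^*\\-q_j^*&0\end{pmatrix}Z_j^{-1}.
$$
\end{lemma}

\begin{proof}
Let $w_j$ be the column vector $(1/\theta_j,-1)$. Then $Z_0w_0=(0,-1)$. On $I_{j+1}$ we have $W_j=U^+((e^{D_j}-1)/\theta_j)$, so $W_jw_{j+1}=w_j$. By induction,
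\begin{equation}\label{w}
Z_jw_j=(0,-1)\quad\text{on }I_j .
\end{equation}
Next, $A_{j+1}=A_jZ_jXZ_j^{-1}$ with $X=\Lambda(-l_j)W_j(\cdot+\om)\Lambda(l_{j+1})W_j^{-1}$. We drop the index $j$. The definitions give
$$
e^{-2l}p(\cdot+\om)=p-f/\theta+p^*,\qquad e^{2l}q(\cdot+\om)=q+\theta f-q^*,
$$
and therefore
$$
X=U^+(p-f/\theta+p^*)\,U^-(q+\theta f-q^*)\,\Lambda(-D\psi)\,U^-(-q)\,U^+(-p).
$$

Outside $I_j$ we have $f=\psi=0$. The support of $q^*$ is disjoint from those of $p$ and $p^*$, so that $X=\left(\begin{smallmatrix}1&p^*\\-q^*&1\end{smallmatrix}\right)$, as required.

On $I_j$ we have $p=f/\theta$ and $q=p^*=q^*=0$. Hence
$$
X=\begin{pmatrix}1-\chi&-\chi/\theta\\\theta\chi&1+\chi\end{pmatrix},
$$
which is the map $y\mapsto y-\theta\chi\det(w_j,y)\,w_j$. By \eqref{w}, its conjugate by $Z_j$ is $U^-(\theta\chi)$.
\end{proof}

\begin{lemma}\label{size}
If $C_*$ is large and $\delta_0$ is small, then
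$$
\log\|Y_j^{\pm1}\|_\infty\le\delta_j^{-d+3\eps},\qquad\|F_j\|_{s,2h}\le e^{-9D_j},
$$
and $\|\theta_j\chi_j\|_{s,2h}\le e^{-D_{j-1}/2}$ for $j\ge1$.
\end{lemma}

\begin{proof}
We first show by induction that
\begin{equation}\label{past}
|\varphi_j|_{\delta_j}+|\log\theta_j|+\log|Z_j|_{\delta_j}\le\delta_j^{-d+3\eps}\le D_j .
\end{equation}
This is clear for $j=0$. If it holds at the index $j$, then \eqref{birk} and \eqref{bump} give
\begin{equation}\label{terms}
\big|e^{-2l_j^{(n)}}\big|_{\delta_j}\le e^{-2n\lambda_j+4D_j},\qquad|f_j|_{\delta_j}+|\chi_j|_{\delta_j}\le e^{CD_j},
\end{equation}
and so $|W_j|_{\delta_j}\le e^{CD_j}$. By \eqref{bump} and the monotonicity of the norms, the left-hand side of \eqref{past} at the index $j+1$ is then at most
$$
C\sum_{i\le j}D_i\delta_i^{-\eps}\le C\delta_j^{-d-\eps}.
$$
The second inequality in \eqref{param} closes the induction.

For $SL_2$-valued maps, the inverse is the adjugate and has the same norms. So \eqref{past} gives the bound on $Y_j^{\pm1}$. From \eqref{past}, \eqref{terms} and \eqref{DT},
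$$
|F_j|_{\delta_j}\le e^{CD_j-2\lambda_jT_j}\le e^{-10D_j}
$$
if $C_*$ is large. Lemma \ref{compare} now gives
$$
\|F_j\|_{s,2h}\le\exp(-10D_j+C\delta_j^{-\nu}),
$$
and, since $0\le\chi_j\le1$,
$$
\|\theta_j\chi_j\|_{s,2h}\le\theta_0\exp(-D_{j-1}+C\delta_j^{-\nu}).
$$
By the first inequality in \eqref{param}, $\delta_j^{-\nu}$ is negligible compared with both $D_j$ and $D_{j-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(2)}\

\smallskip
$\bullet$ {\bf The limit cocycle.} By Lemmas \ref{algebra} and \ref{size}, $A_j$ converges in $\cG^s_{2h}$ to a cocycle $A_\infty$, uniformly with respect to the choice of steps. We claim that
\begin{equation}\label{limit}
L(A_\infty)=\lim\lambda_j .
\end{equation}
Upper semicontinuity gives $L(A_\infty)\ge\lim\lambda_j$. Conversely, outside $I_j$ all the $\chi_i$ with $i\ge j$ vanish, so $\|A_\infty-A_j\|\le Ce^{-9D_j}$ there. Splitting the following integral between $I_j$ and its complement, we get
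\begin{align*}
L(A_\infty)&\le\int\log\|Y_j(x+\om)^{-1}A_\infty(x)Y_j(x)\|\,dx\\
&\le\lambda_j+Ce^{-7D_j}+(2\delta_j)^d\big(C+2\delta_j^{-d+3\eps}\big).
\end{align*}
Letting $j\to\infty$ proves \eqref{limit}.

Let $B$ be the limit obtained when all steps are mild. Then $L(B)=1-c_\psi\sum\delta_j^{3\eps}\ge1/2$. Let $B_J$ be the limit obtained with strong steps at all the good scales of index $j\ge J$, and mild steps otherwise. Each strong step multiplies $\lambda_j$ by $1-c_\psi c_*$, so $L(B_J)=0$. The two constructions have the same $A_J$, hence $B_J\to B$ in $\cG^s_{2h}$.

\medskip
$\bullet$ {\bf Reduction to Schr\"odinger form.} The second row of $A_0U^-(\theta_0\chi_0)$ is $(1,0)$. By Lemma \ref{size}, for small $\delta_0$ every limit $A_\infty=(a_{ik})$ thus satisfies $\|a_{21}-1\|_{s,2h}\le1/2$. So $\log a_{21}$ belongs to $\cG^s_{2h}$ and depends continuously on $A_\infty$.

The divisors $|1+e^{2\pi ik\cdot\om}|\ge2\|2k\cdot\om\|_\T$ are bounded below by a power of $|k|$. The equation $g+g(\cdot+\om)=\log a_{21}$ therefore has a real solution $g\in\cG^s_h$, which depends continuously on $A_\infty$. The cocycle
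$$
A'=\Lambda(g(\cdot+\om))\,A_\infty\,\Lambda(-g)
$$
has $a'_{21}=1$ and determinant one. Consequently
$$
U^+(a'_{22}(\cdot+\om))\,A'\,U^+(-a'_{22})=S_v,\qquad v=a'_{11}+a'_{22}(\cdot+\om).
$$
The map $A_\infty\mapsto v$ is continuous from $\cG^s_{2h}$ to $\cG^s_h$, and conjugation preserves the exponent. Applying it to $B$ and $B_J$ completes the proof. \qed

\appendix
\section{Arithmetic estimates}

\begin{lemma}\label{full}
The set $\cR$ has full measure.
\end{lemma}

\begin{proof}
Fix $a,\gamma,R$. If \eqref{R} fails, then $\|k\cdot\om\|_\T<\gamma R^a\max(R,|k|)^{-d-a}$ for some $k\ne0$. Summing over $k$, this happens on a set of measure at most $C(a,d)\gamma$, uniformly in $R$. By Fatou's lemma, the same bound holds for the set where \eqref{R} fails for all large $R$. Let $\gamma\to0$, and then intersect over $a=1,\frac12,\frac13,\dots$
\end{proof}

The points $k\cdot\om$ with $|k|\le K$ are $\Omega(2K)$-separated modulo $1$. This gives the classical bounds
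\begin{equation}\label{sums}
\sum_{0<|k|\le K}\frac1{\|k\cdot\om\|_\T^{2}}\le\frac4{\Omega(2K)^2},\qquad
\sum_{0<|k|\le K}\frac1{\|k\cdot\om\|_\T}\le\frac{C\log2K}{\Omega(2K)} .
\end{equation}

\begin{lemma}\label{average}
Assume \eqref{R} with $a\le1$, and let $r\le1/R$. If $|\hat f_k|\le B(1+r|k|)^{-2d-3}$ for all $k$, then
$$
\|\cM_nf-\hat f_0\|_\infty\le C(d,\gamma)\,B\,(nr^d)^{-2}(rR)^{-2a}.
$$
In particular, every orbit segment of length $Cr^{-d-1}$ meets every ball of radius $r$.
\end{lemma}

\begin{proof}
The multiplier of $\cM_n$ is bounded by $(2n\|k\cdot\om\|_\T)^{-2}$. By \eqref{sums} and \eqref{R}, the dyadic shell with outer radius $2^i/r$ contributes at most
$$
CB\,n^{-2}\,2^{-i(2d+3)}\,2^{2i(d+a)}\,r^{-2d}(rR)^{-2a}.
$$
Here the shell $i=0$ is $\{0<|k|\le1/r\}$. Sum over $i\ge0$. For the last assertion, take for $f$ a bump of mean one supported in the ball.
\end{proof}

\begin{lemma}\label{tower}
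Let $\om\in\cR$ and $0<\eps<1$. For all small $\delta$, the cubes $\{|x|<\delta\}+n\om$, $|n|\le T+1$, are disjoint for $T=\lfloor\delta^{-d+\eps}\rfloor$. Moreover, there are $c_1>0$ and arbitrarily small values of $\delta$, called good scales, for which they are disjoint for $T=\lfloor c_1\delta^{-d}\rfloor$.
\end{lemma}

\begin{proof}
This is a transference argument. Let $n\ge1$ and let $t$ be the distance from $n\om$ to $\Z^d$. The points $k\cdot\om$ with $0\le k_i\le K/d$ are $\Omega(K)$-separated, and each lies within $Kt/n$ of a multiple of $1/n$. Hence $(K/d)^d\le n+2Kt/\Omega(K)$, so that
$$
n\le\tfrac12(K/d)^d\quad\Longrightarrow\quad t\ge\frac{\Omega(K)K^{d-1}}{4d^d}.
$$
We need $t\ge2\delta$ for $n\le2T+2$. For the first assertion, use \eqref{R} with $a=\eps/2d$ and a fixed $R$, and take $K=\delta^{-1+a}$. For the second, take $K=R$ and $\delta=\gamma/(8d^dR)$, where $R$ runs through the integers satisfying \eqref{R}.
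\end{proof}

\section{Classical tools}

\noindent{\bf(T1) Uniform upper bound} \cite{F}. For a continuous cocycle over an ergodic translation, $\limsup_N\sup u_N\le L(A)$. Applying this at one large scale and using submultiplicativity, one finds that for every $\eta>0$ there is $C$ such that $\|B^{(n)}\|_\infty\le Ce^{n(L(A)+\eta)}$ for all $n$ and all $B$ in a sup-norm neighborhood of $A$.

\medskip
\noindent{\bf(T2) Cartan's estimate.} Let $U\le0$ be plurisubharmonic on the ball of $\C^d$ with real center $x$ and radius $10r$. Let $D$ be the real ball with center $x$ and radius $r$. If $U(x')\ge-t$ for some $x'\in D$ and $t>0$, then
$$
\mes\{y\in D:U(y)<-\eta\}\le C(d)\,e^{-c\eta/t}\,r^d .
$$
For $d=1$ see \cite[Lecture 11]{L}. The general case follows by applying this on the complexification of each real line through $x'$ and integrating in polar coordinates.

\medskip
\noindent{\bf(T3) Semi-algebraic sets} \cite{BPR}, \cite[Chapter 9]{B}. A set defined by a first-order formula with a bounded number of variables, and with at most $B\ge2$ polynomials of degree at most $B$, is semi-algebraic of degree at most $B^C$. If it lies in $[0,1]^d$, the $\tau$-neighborhood of its boundary has measure at most $B^C\tau$ for $\tau\le1$.

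\medskip
\noindent{\bf(T4) Steep planes} \cite[Lemma 9.9]{B}. Let $\mathcal S\subset[0,1]^{2d}$, with coordinates $(\om,x)$, be semi-algebraic of degree $B$ and of measure less than $\mu$, where $\log B\ll\log(1/\mu)$. Let $\epsilon>\mu^{1/2d}$. Then $\mathcal S=\mathcal S_1\cup\mathcal S_2$, where the projection of $\mathcal S_1$ on the $\om$-space has measure at most $B^C\epsilon$, and
$$
\mes_d(\mathcal S_2\cap\Pi)\le B^C\epsilon^{-1}\mu^{1/2d}
$$
for every $d$-plane $\Pi$ on which the unit vectors of the $\om$-coordinates have projections of length less than $\epsilon/100$.

\end{document}
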